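\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cG}{\mathcal G}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\bS}{\mathbf S}
\newcommand{\bn}{\mathbf n}
\newcommand{\bx}{\mathbf x}
\newcommand{\by}{\mathbf y}
\newcommand{\one}{\mathbf 1}
\newcommand{\e}{\varepsilon}
\newcommand{\wrt}{\,\mathrm d}
\newcommand{\cv}[1]{\|#1\|_{\mathrm{Cv}_p}}
\DeclareMathOperator{\sech}{sech}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}

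\title[Failure of transference at the critical angle]{Failure of transference for symmetric contraction semigroups at the critical angle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a symmetric diffusion operator on three-dimensional Gauss space whose $L^p$ functional calculus, for $p\neq2$, is controlled neither by the Fourier multipliers on the boundary of the critical sector nor by the finite-dimensional Ornstein--Uhlenbeck operators. Transference on the critical ray fails by a logarithm, and this order is optimal. We also show that all scalar $L^p$ Fourier multipliers extend to $X$-valued functions only if $X$ is isomorphic to a subspace of a quotient of an $L^p$ space.
\end{abstract}

\maketitle

\section{Introduction}

By a \emph{generator} we mean a nonnegative self-adjoint operator $\cA$ on $L^2$ of a $\sigma$-finite measure space such that $T_t=\exp(-t\cA)$ contracts every $L^p$ norm for $t>0$. A bounded Borel function $m$ is a \emph{universal $L^p$ multiplier} if $m(\cA)$ is bounded on $L^p$ for all generators $\cA$. For $1<p<\infty$, $p\neq2$, put
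$$
\phi_p=\arccos|1-2/p|,\qquad \phi_p^*=\pi/2-\phi_p,\qquad \bS_\theta=\{z\neq0:|\arg z|<\theta\}.
$$

The search for universal multipliers began with Stein \cite{St} and Cowling \cite{Co}. Carbonaro and Dragi\v cevi\'c \cite{CD} proved that $m\in H^\infty(\bS_{\phi_p^*})$ is universal if its boundary values satisfy a H\"ormander condition of order $J>3/2$. Haase and Pannasch \cite{HP} lowered the order to $J>1$, and He \cite{He} treated mixed norms. The sector cannot be narrowed, because of the Ornstein--Uhlenbeck operator
$$
\cL_n=-\Delta+x\cdot\nabla\quad\text{on }L^2(\R^n,\gamma_n),
$$
where $\gamma_n$ is the standard Gaussian measure and $\Delta=\sum\partial_k^2$. Indeed, a continuous $m$ with $\sup_{\tau>0}\|m(\tau\cL_n)\|_p<\infty$ must belong to $H^\infty(\bS_{\phi^*_p})$; see \cite{GMMST,HMM}.

The domain of holomorphy is therefore known. What remains of the problem of describing the universal multipliers is their behaviour on the two boundary rays. Here the existing results suggest two questions.
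\begin{itemize}
\item[(Q1)] Is $m\in H^\infty(\bS_{\phi_p^*})$ universal whenever its boundary functions $r\mapsto m(re^{\pm i\phi_p^*})\one_{\{r>0\}}$ are Fourier multipliers of $L^p(\R)$?
\item[(Q2)] Is $m$ universal whenever $\sup_{\tau>0}\|m(\tau\cL_n)\|_p<\infty$ for every $n$?
\end{itemize}
A positive answer to (Q1) would contain the scalar H\"ormander-type theorems above. The analogous statement for the right half-plane is true, by the transference principle of Coifman and Weiss \cite{CW,Co}. On homogeneous trees a boundary condition of this kind characterizes the spherical multipliers \cite{CMW}. On rank one symmetric spaces it suffices, together with a Mihlin condition at infinity \cite{Wr}. Moreover, the semigroup $(T_{te^{i\phi_p}})_{t\geq0}$, to which one would apply transference, is always contractive on $L^p$ \cite{LP,Kr}. Question (Q2) asks whether the operators that determine the optimal angle also determine the whole class.

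\subsection*{Main result}
Both questions have a negative answer, and one explicit operator serves for all $p$. Write the points of $\R^3$ as $(u,\omega)\in\R\times\R^2$. Fix a smooth $\chi_0:\R\to[0,1]$, supported in $[-2,2]$ and equal to $1$ on $[-1,1]$, and consider the unit vectors $\bn(v)=(\sech v,\tanh v)$. Let $\cA_*$ be the operator associated with the closure in $L^2(\gamma_3)$ of the form
\begin{equation}\label{eq: form}
\int\Big(|\nabla f|^2+\sum_{l\geq1}4^l\chi_0\Big(\frac{u-4^l}{l}\Big)\big|\bn(u-4^l)\cdot\nabla_\omega f\big|^2\Big)\wrt\gamma_3,\qquad f\in C_c^\infty(\R^3).
\end{equation}
The closure is a Dirichlet form, so $\cA_*$ is a generator. It is elliptic, has smooth coefficients, and inherits the logarithmic Sobolev inequality from $\cL_3$.

\begin{theorem}[A multiplier that is not universal]\label{t: main}
For every $p\in(1,\infty)\setminus\{2\}$ there is a function $m\in H^\infty(\bS_{\phi_p^*})$, continuous on the closed sector, such that
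\begin{itemize}
\item[(i)] both boundary functions of $m$ are Fourier multipliers of $L^p(\R)$;
\item[(ii)] $\sup_{\tau>0}\|m(\tau\cL_n)\|_p<\infty$ for every $n\in\N$;
\item[(iii)] $m(\cA_*)$ is unbounded on $L^p(\gamma_3)$.
\end{itemize}
\end{theorem}

This follows from a sharp quantitative statement. For a finite complex measure $\mu$ on $[0,\infty)$, let $\cv\mu$ be the norm of convolution with $\mu$ on $L^p(\R)$, and set
$$
m_\mu(z)=\int\exp(-te^{i\phi_p}z)\wrt\mu(t),\qquad\text{so that}\qquad m_\mu(\cA)=\int T_{te^{i\phi_p}}\wrt\mu(t).
$$
Let $\cK_N(\cA)$ be the least constant such that $\|m_\mu(\cA)\|_p\leq\cK_N(\cA)\cv\mu$ whenever $\mu$ is supported in an interval $[s,Ns]$, $s>0$. Transference on the critical ray would make $\cK_N(\cA)$ bounded in $N$.

\begin{theorem}[Transference constants]\label{t: log}
Let $p\in(1,\infty)\setminus\{2\}$. There is $\beta=\beta(p)\in(0,1)$ such that, for all integers $N\geq2$,
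\begin{itemize}
\item[(i)] $\cK_N(\cA)\leq C(p)\log N$ for every generator $\cA$;
\item[(ii)] $\cK_N(\cA_*)\geq c(p)\log N$, with $c(p)>0$, even if only measures carried by progressions $h\N$, $h>0$, are allowed;
\item[(iii)] $\cK_N(\cL_n)\leq C(n,p)(\log N)^\beta$ for every $n\in\N$.
\end{itemize}
\end{theorem}

Part (i) is due to Haase \cite{Ha} and holds for every bounded semigroup on $L^p$. Part (ii) says that, on the critical ray, neither contractivity nor the origin of the semigroup in a symmetric diffusion improves the order of this general bound.

We do not obtain a description of the class of universal multipliers; the theorems show that the two natural candidates fail. The constant in (iii) depends on $n$, and we leave open whether the Ornstein--Uhlenbeck operator on Wiener space is extremal. We also do not know the answer to (Q1) for boundary functions that are multipliers of $L^s(\R)$ for some $s$ with $|1/s-1/2|>|1/p-1/2|$.

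\subsection*{Consequences}
Cowling's method rests on dilating the semigroup to a group. By Theorem~\ref{t: log}, this is impossible at the critical angle. For $\cA_*$ there is no factorization $T_{te^{i\phi_p}}=QV_tJ$, $t\geq0$, with $Q,J$ bounded and $(V_t)$ a bounded $C_0$-group on an $L^p$ space, since the argument of \cite{CW} would then bound $\cK_N(\cA_*)$.

If $\mu$ is finitely supported in $h\N$, then $m_\mu(\cA_*)$ is a polynomial in the contraction $T_{he^{i\phi_p}}$, and $\cv\mu$ is the norm of the same polynomial in the shift on $\ell^p$. Hence complex-time diffusion operators violate Matsaev's inequality by arbitrarily large factors. That the inequality can fail with constant $1$ was found by Drury \cite{Dr} for $p=4$.

One step of the proof, Theorem~\ref{t: embed} below, realizes every matrix as a compression of a Fourier multiplier of comparable norm. It has the following consequence.

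\begin{corollary}\label{c: SQ}
Let $p\in(1,\infty)\setminus\{2\}$ and let $X$ be a complex Banach space. Every Fourier multiplier of $L^p(\R)$ extends boundedly to $L^p(\R;X)$ if and only if $X$ is isomorphic to a subspace of a quotient of an $L^p$ space.
\end{corollary}

Kwapie\'n \cite{Kw} proved this with all operators on $L^p$ in place of Fourier multipliers. For the Schatten class $X=S^p$, multipliers that do not extend were constructed in \cite{Pi,Ar}.

\subsection*{Outline of the proof}
On the critical ray the semigroup of $\cA_*$ transports certain waves without loss of $L^p$ norm. The turning of the direction $\bn$ pulls these waves apart, so that they start with almost equal moduli and end with almost disjoint supports. This is the effect of the Hausdorff--Young map, and the computation is related to Janson's proof \cite{Ja} of the complex hypercontractive inequalities that go back to Beckner \cite{Be}. As in Meyer's lemma in Fefferman's work on the ball multiplier \cite{Fe}, a bound for $m_\mu(\cA_*)$ then yields a square function inequality (Proposition~\ref{p: square}).

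We test this inequality on the lower triangular part of the Hilbert matrix, which is bounded between two suitable mixed-norm spaces (Lemma~\ref{l: triangle}). Theorem~\ref{t: embed} turns that matrix into a scalar measure $\mu$.

For $\cL_n$, the semigroup on the critical ray belongs to a holomorphic family in which the diffusion coefficient varies. Transference holds when the coefficient is real, and the two-constants theorem gives the exponent $\beta<1$.

\subsection*{Organization of the paper}
Section~\ref{s: prep} collects notation and known facts. In Section~\ref{s: deduction} we state the square function inequality and the embedding theorem and show how the main results follow. These two ingredients are proved in Sections~\ref{s: waves} and~\ref{s: embed}; the latter also contains the proof of Corollary~\ref{c: SQ}. Section~\ref{s: OU} proves Theorem~\ref{t: log}\,(iii).

\section{Preparation}\label{s: prep}

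Let $q=p/(p-1)$. Replacing $p$ by $q$ changes neither $\phi_p$, nor $\cv\mu$, nor the norms of $m(\cA_*)$ and $m(\cL_n)$, since these operators are their own transposes. Theorem~\ref{t: log}\,(i) is covered for all $p$ by Lemma~\ref{l: haase}. Apart from that lemma, \emph{we assume that $p>2$} unless we say otherwise. We write
$$
\phi=\phi_p,\qquad \sigma=\frac12-\frac1p,\qquad \kappa=\frac{\sin\phi}2,\qquad \alpha=\frac{1-e^{-i\phi}}2 .
$$
Constants implicit in $\lesssim$ depend only on $p$ and on any subscripts.

\subsection*{Transference}
We use the notation $\cv\cdot$ also for kernels on $\Z^n$. The following facts are classical; see \cite{CW}, and \cite{Fen} for the dilation behind (T3).
\begin{itemize}
\item[(T1)] We have $\|\widehat\mu\|_\infty\leq\cv\mu$. The norm $\cv\mu$ is invariant under dilations and under multiplication by characters. Hence $\cv{\rho(\cdot/s)\mu}\leq C(\rho)\cv\mu$ for $\rho\in C_c^\infty(\R)$ and $s>0$.
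\item[(T2)] If $k$ is finitely supported on $\Z^n$ and $\pi:\Z^n\to\R$ is a homomorphism, the image measure satisfies $\cv{\pi_*k}\leq\cv k$.
\item[(T3)] If $(U_t)$ is a $C_0$-semigroup of positive contractions on $L^p$, then $\|\int U_t\wrt\mu(t)\|_p\leq\cv\mu$.
\end{itemize}

We need Haase's estimate for local semigroups, so we recall its proof.

\begin{lemma}[\cite{Ha}]\label{l: haase}
Let $(U_t)_{0\leq t\leq b}$ be strongly continuous on $L^p$, with $\|U_t\|_p\leq K$ and $U_{t+t'}=U_tU_{t'}$ for $t+t'\leq b$. If $N\geq2$ and $\mu$ is supported in $[s,Ns]\cap(0,b]$, then $\|\int U_t\wrt\mu(t)\|_p\lesssim K^2\log N\,\cv\mu$.
\end{lemma}

\begin{proof}
By (T1) and a smooth dyadic partition of unity, we may assume that $\mu$ is supported in $[b'/4,b']$ with $b'\leq b$. Given $f$, put $h(r)=U_{-r}f$ for $-b'\leq r\leq0$, and $h(r)=0$ otherwise. For $0<r<b'/4$ we have $\int U_tf\wrt\mu(t)=U_r[(\mu*h)(r)]$. Take $p$-th powers of the norms and integrate in $r$. By Fubini's theorem,
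$$
\frac{b'}4\Big\|\int U_tf\wrt\mu(t)\Big\|_p^p\leq K^p\cv\mu^p\int\|h(r)\|_p^p\wrt r\leq b'K^{2p}\cv\mu^p\|f\|_p^p .\qedhere
$$
\end{proof}

\subsection*{Passing to Lebesgue measure}
Since $\cos\phi=1-2/p$, we have
$$
\Re\alpha=1/p,\quad e^{i\phi}(1-2\alpha)=1,\quad e^{i\phi}\alpha(1-\alpha)=i\kappa,\quad e^{i\phi}\alpha=i\kappa-1/p .
$$
Thus multiplication by $e^{\alpha|x|^2/2}$ is a constant multiple of an isometry of $L^p(\R^n)$ onto $L^p(\gamma_n)$, and
\begin{equation}\label{eq: gauge}
e^{i\phi}e^{-\alpha|x|^2/2}\cL_ne^{\alpha|x|^2/2}=\cG_{e^{i\phi}},\quad\text{where}\quad \cG_a=-a\Delta+x\cdot\nabla+\frac np+i\kappa(|x|^2-n).
\end{equation}

\subsection*{Mixed norms}
Let $\Theta$ be a finite set and let $r_\theta$ be the coordinate functions on the group $\{\pm1\}^\Theta$, with its probability Haar measure. Define $R:\ell^2(\Theta)\to L^p(\{\pm1\}^\Theta)$ by $Rf=\sum f_\theta r_\theta$, and let $Pg=(\int g r_\theta)_\theta$. By the inequalities of Bessel and Khintchine,
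\begin{equation}\label{eq: PR}
PR=I,\qquad\|P\|\leq1,\qquad\|R\|\leq\sqrt p .
\end{equation}
More generally, suppose that $\Theta$ is partitioned into blocks $\Gamma$ with weights $w_\Gamma>0$, and that $X=\C^\Theta$ has the \emph{mixed norm} $\|f\|_X^p=\sum_\Gamma w_\Gamma(\sum_{\theta\in\Gamma}|f_\theta|^2)^{p/2}$. Working block by block, we get $R:X\to\ell^p_d$ and $P:\ell^p_d\to X$, for some $d$, satisfying \eqref{eq: PR}. Each coordinate of $\ell_d^p$ belongs to one block, and, as $|r_\theta|=1$,
\begin{equation}\label{eq: Rsq}
\Big\|\Big(\sum_\theta|f_\theta\,R\one_\theta|^2\Big)^{1/2}\Big\|_p=\|f\|_X .
\end{equation}

\section{Square function inequality and proof of the main results}\label{s: deduction}

We begin with the two principal ingredients. For $y,v\in\R$ let
$$
g(y)=\big((2\pi)^{-1/2}e^{-y^2/2}\big)^{1/p},\qquad b(v)=2\sqrt p\,(1+e^{-2v})^{-1/2}.
$$
Note that $\|g\|_p=1$ and that $b(v)$ is comparable to $e^v$ for $v\leq0$.

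\begin{proposition}[Square function inequality]\label{p: square}
Let $T_z=\exp(-z\cA_*)$ and let $\mu$ be finitely supported in $(0,\infty)$. Suppose that
$$
\Big\|\int e^{i\xi t}\,T_{\tau te^{i\phi}}\wrt\mu(t)\Big\|_p\leq K\qquad\text{for all }\xi\in\R,\ \tau>0 .
$$
For a finite family $\chi=(\chi_\lambda)$ of finitely supported functions on $\R$, indexed by real numbers $\lambda$, put
$$
\mathcal S(\chi)=\sum_{v\in\R}\int_\R\Big(\sum_\lambda|\chi_\lambda(v)|^2g\big(y-\lambda b(v)\big)^2\Big)^{p/2}\wrt y .
$$
Then $\mathcal S\big((\mu*\chi_\lambda)_\lambda\big)\leq K^p\mathcal S(\chi)$.
\end{proposition}

\begin{theorem}[Matrices as convolutions]\label{t: embed}
Let $p\in(1,\infty)\setminus\{2\}$ and $d\in\N$. There exist $n\in\N$ and finitely supported functions $B_r,C_s,\varphi_s,\psi_r$ on $\Z^n$, $1\leq r,s\leq d$, with the following properties, where the constants do not depend on $d$:
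\begin{itemize}
\item[(a)] $\sum_s\|C_s*f\|_p^p\lesssim\|f\|_p^p$ for all $f$;
\item[(b)] $\|\sum_rB_r*f_r\|_p^p\lesssim\sum_r\|f_r\|_p^p$ for all $f_1,\dots,f_d$;
\item[(c)] the $\varphi_s$ have disjoint supports, so do the $\psi_r$, and $\|\varphi_s\|_p+\|\psi_r\|_q\lesssim1$;
\item[(d)] $\sum_{z}(B_r*C_s*\varphi_{s'})(z)\,\psi_{r'}(z)=\delta_{rr'}\delta_{ss'}$.
\end{itemize}
\end{theorem}

We shall apply Theorem~\ref{t: embed} to the following operator. Let $\Sigma=\{0,1\}^N$, and let $\E_{i,j}$ denote averaging over the coordinates $\e_{i+1},\dots,\e_j$ of $\e\in\Sigma$. On $\C^\Sigma$ consider the mixed norms
$$
\|f\|_{X_j}^p=\sum_{\e_{j+1},\dots,\e_N}\Big(\sum_{\e_1,\dots,\e_j}|f(\e)|^2\Big)^{p/2},\qquad
\|f\|_{Y_i}^p=\sum_{\e\in\Sigma}\big(\E_{i,N}|f|^2(\e)\big)^{p/2}.
$$
Let $X$ and $Y$ be the $\ell^p$-sums of $X_1,\dots,X_N$ and of $Y_1,\dots,Y_N$.

\begin{lemma}\label{l: triangle}
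The operator $H:X\to Y$, $(Hf)_i=\sum_{j<i}f_j/(i-j)$, satisfies $\|H\|\lesssim1$.
\end{lemma}

\begin{proof}
For $i\leq j$, Jensen's inequality and the superadditivity of $t\mapsto t^{p/2}$ give
$$
\|f\|_{Y_i}^p\leq\sum_\e\big(\E_{i,j}|f|^2(\e)\big)^{p/2}\leq2^{-\sigma p(j-i)}\|f\|_{X_j}^p .
$$
The case $i=j$ shows that $\|f\|_{Y_i}\leq\|f\|_{\ell^p(\Sigma)}\leq\|f\|_{X_j}$ for all $i,j$. Now write
$$
(Hf)_i=\sum_{j\neq i}\frac{f_j}{i-j}+\sum_{j>i}\frac{f_j}{j-i}.
$$
The first term is bounded from $X$ to $Y$ because the discrete Hilbert transform is bounded on $\ell^p(\Z;\ell^p(\Sigma))$. The second has norm at most $\sum_{t\geq1}2^{-\sigma t}/t$.
\end{proof}

\subsection*{Proof of Theorem~\ref{t: log}\,(ii)}
Let $\cK$ be defined like $\cK_N(\cA_*)$, but using only measures carried by progressions $h\N$.

\emph{Step 1: the kernel.} Let $a=(a_{rs})$ be the matrix of $RHP$, where $P$ is associated with $X$ and $R$ with $Y$. Its norm on $\ell^p$ is $\lesssim1$. Each column index $s$ belongs to a summand $X_{j(s)}$ and each row index $r$ to a summand $Y_{i(r)}$. Moreover, $a_{rs}=0$ unless $i(r)>j(s)$. Apply Theorem~\ref{t: embed} with $d$ at least the number of rows and of columns, and define on $\Z\times\Z^n$
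$$
k=\sum_{r,s}a_{rs}\,(\delta_{i(r)}\otimes B_r)*(\delta_{-j(s)}\otimes C_s).
$$
By (a) and (b), $\cv k\lesssim1$. The support of $k$ lies in $\{1,\dots,N-1\}\times\Z^n$.

For $\e\in\Sigma$ let $x^\e=R(\one_\e,\dots,\one_\e)$, with $R$ now associated with $X$, and put $f_\e=\sum_sx^\e_s\,\delta_{j(s)}\otimes\varphi_s$. Let $h_i=\sum_{1\leq t<i}1/t$. By (d) and $PR=I$,
\begin{equation}\label{eq: recover}
\sum_z(k*f_\e)(i(r),z)\,\psi_r(z)=(ax^\e)_r,\qquad ax^\e=R(h_1\one_\e,\dots,h_N\one_\e).
\end{equation}

\emph{Step 2: passage to the line.} For a large $L$ put
$$
\lambda(\e)=\sum_{l=1}^N\e_l\,e^{(N-l+1/2)L},\qquad g_{j,\e}(y)=g\big(y-\lambda(\e)\,b((j-N)L)\big).
$$
For a large integer $D$ let $\pi(j,z)=L(j+z_1D^{-1}+\dots+z_nD^{-n})$ and $\mu=\pi_*k$. Then $\pi$ is injective on the union of the supports of all $f_\e$ and $k*f_\e$. The measure $\mu$ is carried by $LD^{-n}\N$ and by an interval $[s,Ns]$. By (T1) and (T2), Proposition~\ref{p: square} applies with $K\lesssim\cK$. We use it with $\chi_{\lambda(\e)}=(\pi_*f_\e)(\cdot+NL)$ and let $D\to\infty$. Since $\pi(j,z)\to jL$, we obtain
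\begin{equation}\label{eq: tested}
\sum_{i,z}\int\Big(\sum_\e|k*f_\e(i,z)|^2g_{i,\e}^2\Big)^{p/2}\wrt y\lesssim\cK^p\sum_{j,z}\int\Big(\sum_\e|f_\e(j,z)|^2g_{j,\e}^2\Big)^{p/2}\wrt y .
\end{equation}
Write $G_j(y)=(g_{j,\e}(y))_{\e\in\Sigma}$. By (c) and \eqref{eq: Rsq}, the sum on the right of \eqref{eq: tested} is
$$
\lesssim\sum_s\int\Big(\sum_\e|x_s^\e|^2g^2_{j(s),\e}\Big)^{p/2}\wrt y=\sum_j\int\|G_j\|_{X_j}^p\wrt y .
$$
By \eqref{eq: recover}, (c), H\"older's inequality for $\ell^2(\Sigma)$-valued functions and \eqref{eq: Rsq}, the sum on the left is
$$
\gtrsim\sum_r\int\Big(\sum_\e|(ax^\e)_r|^2g^2_{i(r),\e}\Big)^{p/2}\wrt y=\sum_ih_i^p\int\|G_i\|_{Y_i}^p\wrt y .
$$

\emph{Step 3: the limit $L\to\infty$.} Suppose that $\e$ and $\e'$ first differ in the coordinate $l$. Then $g_{j,\e}$ and $g_{j,\e'}$ are translates of $g$ at a mutual distance comparable to $e^{(j-l+1/2)L}$. This distance tends to $\infty$ if $l\leq j$ and to $0$ if $l>j$. Hence the functions in each inner sum defining $\|G_j\|_{X_j}$ are asymptotically disjoint in $L^p$, while those in each average defining $\|G_j\|_{Y_j}$ are asymptotically equal. It follows that
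$$
\int\|G_j\|_{X_j}^p\wrt y\to2^N,\qquad\int\|G_j\|_{Y_j}^p\wrt y\to2^N .
$$
We conclude that $\sum_{i=1}^Nh_i^p\lesssim\cK^pN$. Since $h_i\geq\log i$, this gives $\cK\gtrsim\log N$.\qed

\subsection*{Proof of Theorem~\ref{t: main}}
We use Theorem~\ref{t: log}. For $N\geq3$ choose $\mu_N$, supported in an interval $[s,Ns]$, with
$$
\cv{\mu_N}=(\log N)^{-\beta},\qquad\|m_{\mu_N}(\cA_*)\|_p\gtrsim(\log N)^{1-\beta}.
$$
For $c=(c_N)\in\ell^1$ put $m^c=\sum c_Nm_{\mu_N}$. By (T1) and the maximum principle, $|m_{\mu_N}|\leq1$ on the half-plane $\Re(e^{i\phi}z)\geq0$, which contains the closed sector. So $m^c$ is bounded and continuous there, and holomorphic inside.

We have $m_{\mu_N}(re^{i\phi_p^*})=\int e^{-itr}\wrt\mu_N(t)$ for $r\in\R$. As $\one_{\{r>0\}}$ is a Fourier multiplier, so is the upper boundary function of $m^c$. The lower ray is interior to the half-plane, so Cauchy's estimates and Mihlin's theorem apply to it. This proves (i) for every $c$. Property (ii) follows for every $c$ from Theorem~\ref{t: log}\,(iii) and the dilation invariance in (T1).

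The map $c\mapsto m^c(\cA_*)$ is continuous from $\ell^1$ to the operators on $L^2$. If all its values were bounded on $L^p$, the closed graph theorem would give $\sup_N\|m_{\mu_N}(\cA_*)\|_p<\infty$, which is false. Hence (iii) holds for some $c$.\qed

\section{Proof of Proposition~\ref{p: square}}\label{s: waves}

Let
$$
\cN_v=-(\bn(v)\cdot\nabla_\omega)^2+(\bn(v)\cdot\omega)(\bn(v)\cdot\nabla_\omega)
$$
be the Ornstein--Uhlenbeck operator on $\R^2$ in the direction $\bn(v)$. The cutoffs in \eqref{eq: form} have disjoint supports. Hence, for $c=4^l$ and $v=u-c$,
\begin{equation}\label{eq: local}
\cA_*=\cL_3+c\,\cN_v\qquad\text{in the region }|v|\leq l .
\end{equation}

\subsection*{Waves that keep their norm}
Put $\bx=(1,0)$, $\by(v)=(-\tanh v,\sech v)$ and
$$
\zeta(v)=i\big(e^{-i\phi/2}\bx+e^{i\phi/2}\by(v)\big)\in\C^2 .
$$
With the bilinear dot product on $\C^2$, define for $\lambda\in\R$
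$$
F_\lambda(v,\omega)=\exp\Big(\lambda\,\zeta(v)\cdot\omega-\frac{\lambda^2}2\zeta(v)\cdot\zeta(v)-\frac{2\lambda^2}q\Big).
$$

\begin{lemma}\label{l: waves}
We have $(\partial_v+e^{i\phi}\cN_v)F_\lambda=0$. Moreover, $|F_\lambda(v,\cdot)|^p\wrt\gamma_2$ is the Gaussian probability measure with covariance $I$ and mean $\lambda\sqrt p\,(\bx-\by(v))$, and $\sqrt p\,|\bx-\by(v)|=b(v)$.
\end{lemma}

\begin{proof}
One has $\bn\cdot\by=0$ and $\by'=-(\bn\cdot\bx)\bn$. Therefore $\zeta'=-e^{i\phi}(\bn\cdot\zeta)\bn$. The equation follows, because
$$
\partial_vF_\lambda=\lambda\,\zeta'\cdot(\omega-\lambda\zeta)F_\lambda,\qquad\cN_vF_\lambda=\lambda(\bn\cdot\zeta)\,\bn\cdot(\omega-\lambda\zeta)F_\lambda .
$$
Since $\sin^2(\phi/2)=1/p$, we have $\Re\zeta=p^{-1/2}(\bx-\by)$ and $\Im\zeta=q^{-1/2}(\bx+\by)$. Consequently
$$
(p-1)|\Re\zeta|^2+|\Im\zeta|^2=\frac{|\bx-\by|^2+|\bx+\by|^2}q=\frac4q,
$$
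which gives $|F_\lambda|^p=\exp(p\lambda\Re\zeta\cdot\omega-|p\lambda\Re\zeta|^2/2)$. Finally, $|\bx-\by|^2=2+2\tanh v=4/(1+e^{-2v})$.
\end{proof}

\subsection*{The semigroup far from the origin}
For $c=4^l$ define an isometry of $L^p(\mathrm dv\otimes\gamma_2)$ onto $L^p(\gamma_3)$ by
$$
\cJ_cW(u,\omega)=(2\pi)^{1/(2p)}e^{\alpha u^2/2-i\kappa v^2}W(v,\omega),\qquad v=u-c .
$$
Let $\partial=\partial_v-2i\kappa v$. By \eqref{eq: gauge} with $n=1$ and by \eqref{eq: local}, in the region $|v|\leq l$ we have
\begin{align*}
e^{i\phi}\cJ_c^{-1}\cA_*\cJ_c&=-e^{i\phi}\partial^2+(c+v)\partial+\frac1p+i\kappa\big((c+v)^2-1\big)+e^{i\phi}(\cL_2+c\,\cN_v)\\
&=i\kappa c^2+c\,(\partial_v+e^{i\phi}\cN_v)+\mathcal R .
\end{align*}
Here $\mathcal R=-e^{i\phi}\partial^2+v\partial+1/p+i\kappa(v^2-1)+e^{i\phi}\cL_2$ does not depend on $c$.

Fix $\chi\in C_c^\infty(\R)$ and $t>0$, and let $W_s(v,\omega)=\chi(v-s)F_\lambda(v,\omega)$ for $0\leq s\leq t$. By Lemma~\ref{l: waves}, $\partial_sW_s=-(\partial_v+e^{i\phi}\cN_v)W_s$. For large $l$ all the $W_s$ are supported in $|v|<l$. Their derivatives grow at most exponentially in $\omega$, so a cutoff in $\omega$ shows that $\cJ_cW_s$ lies in the domain of $\cA_*$. The operators
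$$
U_s^c=e^{i\kappa cs}\cJ_c^{-1}T_{se^{i\phi}/c}\,\cJ_c
$$
are contractions on $L^p$. Duhamel's formula, applied to $\cJ_cW_s$ in $L^2(\gamma_3)$, gives
$$
W_t-U_t^cW_0=\frac1c\int_0^tU^c_{t-s}\mathcal RW_s\wrt s .
$$
Thus $U^c_t(\chi F_\lambda)\to\chi(\cdot-t)F_\lambda$ in $L^p$ as $l\to\infty$.

By hypothesis, $\|\int U_t^c\wrt\mu(t)\|_p\leq K$. Hence, for any finite family of functions $\chi_\lambda\in C_c^\infty(\R)$,
$$
\Big\|\sum_\lambda(\mu*\chi_\lambda)F_\lambda\Big\|_p\leq K\Big\|\sum_\lambda\chi_\lambda F_\lambda\Big\|_p .
$$
Multiply the $\chi_\lambda$ by independent standard complex Gaussian variables and average the $p$-th powers. This gives
$$
\Big\|\Big(\sum_\lambda|\mu*\chi_\lambda|^2|F_\lambda|^2\Big)^{1/2}\Big\|_p\leq K\Big\|\Big(\sum_\lambda|\chi_\lambda|^2|F_\lambda|^2\Big)^{1/2}\Big\|_p .
$$
For finitely supported $\chi_\lambda$, apply this to $\sum_v\chi_\lambda(v)\,\delta^{-1/p}\chi_0((\cdot-v)/\delta)$ and let $\delta\to0$. The integrals in $v$ become sums. For each $v$, use Lemma~\ref{l: waves} and integrate out the component of $\omega$ orthogonal to $\bx-\by(v)$. The result is Proposition~\ref{p: square}.\qed

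\section{Proof of Theorem~\ref{t: embed}}\label{s: embed}

Transposition exchanges (a) with (b), $\varphi$ with $\psi$, and $p$ with $q$. So we may again assume that $p>2$. We first work on finite abelian groups with probability Haar measure. Let $M>d$ be an odd prime. It will be taken large, and $o(1)$ refers to $M\to\infty$ with $p$ and $d$ fixed.

\subsection*{Different inputs with a common output}
On $\Z_M$ let $\eta_s(x)=e^{2\pi isx^2/M}$, $1\leq s\leq d$, and define the convolution operators
$$
K_sf(x)=M^{1/p}\langle f,\eta_s(\cdot-x)\rangle .
$$
The translates of each $\eta_s$ form an orthonormal basis. Hence, with the unit vector $\xi=M^{1/p}\one_{\{0\}}$ of $L^p(\Z_M)$,
\begin{equation}\label{eq: chirp}
K_s\eta_s=\xi,\qquad\|K_sf\|_p\leq\|f\|_2,\qquad\|K_sf\|_2=M^{-\sigma}\|f\|_2 .
\end{equation}
The last two relations hold for Hilbert-valued $f$ as well. The next lemma is a large values argument of the Hal\'asz--Montgomery type.

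\begin{lemma}\label{l: col}
If $M$ is large, then $\sum_s\|K_sf\|_p^p\leq2^p\|f\|_p^p$.
\end{lemma}

\begin{proof}
It suffices to bound the sum by $2^p$ when $\|f\|_2=1$. The sum consists of the $p$-th powers of the $dM$ numbers $|\langle f,\eta_s(\cdot-x)\rangle|$, whose squares add up to $d$. For $s\neq s'$, the inner product of translates of $\eta_s$ and $\eta_{s'}$ is a Gauss sum of modulus $M^{-1/2}$. So the Gram matrix of any $\nu=\lfloor\sqrt M\rfloor$ of the vectors has norm at most $2$. Hence the $\nu$ largest squares add up to at most $2$, and every other square is at most $2/\nu$. The sum is therefore at most $2^{p/2}+d(2/\nu)^{p/2-1}$.
\end{proof}

\subsection*{A common input with different outputs}
We construct two contractions $S$ and $V$ that attain their norm at the same function. The adjoint $S^*$ almost annihilates functions that are spread out, and $V^*$ almost annihilates concentrated ones.

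Let $\Omega=\Z_M^2\times\Z_M$, with points $(x,y)$. For $\theta\in\Z_M$ put $\pi_\theta(x)=x_2-\theta x_1$, and let $E_\theta$ denote averaging in $x$ over the lines on which $\pi_\theta$ is constant. If $E_\theta f=\widetilde f\circ\pi_\theta$, set $K^\theta f=(K_1\widetilde f)\circ\pi_\theta$. Both $E_\theta$ and $K^\theta$ are convolution operators in $x$.

Consider families $f=(f_\theta)_{\theta\in\Z_M}$ of Hilbert-valued functions on $\Omega$, with $|f|=(\sum_\theta|f_\theta|^2)^{1/2}$. Define
$$
(Sf)_\theta=K^\theta f_\theta,\qquad(Vf)_\theta(x,y)=M^{-\sigma}(E_\theta f_\theta)(x,y+\theta).
$$
The family $\eta$ with components $\eta_1(\pi_\theta x)\one_{\{y=\theta\}}$ satisfies $|\eta|=1$, $|S\eta|(x,y)=\xi(\pi_yx)$ and $|V\eta|(x,y)=\xi(y)$. Thus
\begin{equation}\label{eq: common}
\|\eta\|_p=\|S\eta\|_p=\|V\eta\|_p=1 .
\end{equation}

\begin{lemma}\label{l: SV}
The adjoints $S^*$ and $V^*$ are contractions on $L^q$. Moreover:
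\begin{itemize}
\item[(i)] $\|S^*f(\cdot,y)\|_q\leq M^{-\sigma}\|f(\cdot,y)\|_2$ for each $y$;
\item[(ii)] if each $f(\cdot,y)$ is supported in a set of measure at most $\delta$, then $\|V^*f\|_q\leq(\delta+1/M)^{c(p)}\|f\|_q$, where $c(p)>0$.
\end{itemize}
\end{lemma}

\begin{proof}
Fix $y$. By Minkowski's inequality and \eqref{eq: chirp},
$$
\|Sf\|_p\leq\Big(\sum_\theta\|K^\theta f_\theta\|_p^2\Big)^{1/2}\leq\|f\|_2\leq\|f\|_p .
$$
Also $\|S^*f\|_q\leq\|S^*f\|_2\leq M^{-\sigma}\|f\|_2$. This proves the claims about $S$.

Suppose that $f$ vanishes outside $Z\subset\Omega$. By H\"older's inequality, $|E_\theta f_\theta|^q\leq(E_\theta\one_Z)^{q-1}E_\theta|f_\theta|^q$. Since $\ell^q\subset\ell^2$ and $\sigma q=1-q/2$, we get
\begin{align*}
\|V^*f\|_q^q&\leq M^{q/2-1}\sum_\theta\|E_\theta f_\theta\|_q^q\leq M^{q/2-1}\int\sum_\theta(E_\theta\one_Z)^{q-1}|f_\theta|^q\\
&\leq\int|f|^q\Big(\frac1M\sum_\theta(E_\theta\one_Z)^{\varrho}\Big)^{1-q/2},\qquad\varrho=\frac{2(q-1)}{2-q}.
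\end{align*}
The choice $Z=\Omega$ shows that $V^*$ is a contraction. Distinct lines through $x$ meet only at $x$, so under the assumption of (ii) we have $M^{-1}\sum_\theta E_\theta\one_Z\leq\delta+1/M$ everywhere. As $E_\theta\one_Z\leq1$, the last average in the display is at most $(\delta+1/M)^{\min\{1,\varrho\}}$.
\end{proof}

On functions from $\Omega^d$ to $\ell^2(\Z_M^d)$, let $S_l$ and $V_l$ act in the $l$-th group of variables $(x^l,y^l,\theta_l)$. Operators with different indices commute, and Lemma~\ref{l: SV} applies to each of them. Put
$$
B_r^0=S_r\prod_{l\neq r}V_l,\qquad1\leq r\leq d .
$$

\begin{lemma}\label{l: row}
If $M$ is large, then $\|\sum_rB_r^0f_r\|_p^p\leq2^p\sum_r\|f_r\|_p^p$.
\end{lemma}

\begin{proof}
We prove the dual inequality. Given $f$, let $\bar f_l$ be the $L^q$ norm of $|f|$ in the variable $x^l$, and let $Z_l=\{|f|>M^{\sigma/2}\bar f_l\}$. The sections of $Z_l$ in the variable $x^l$ have measure at most $M^{-\sigma q/2}$. By Lemma~\ref{l: SV},
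$$
\|S_r^*(f\one_{Z_r^c})\|_q\leq M^{-\sigma/2}\|f\|_q,\qquad\|V_l^*(f\one_Z)\|_q\leq o(1)\|f\|_q\quad\text{for }Z\subset Z_l .
$$
Let $Z_r'=Z_r\setminus\bigcup_{l\neq r}Z_l$. Its complement is a disjoint union of $Z_r^c$ and of subsets of the $Z_l$, $l\neq r$. Therefore
$$
\|(B_r^0)^*f\|_q\leq\|f\one_{Z_r'}\|_q+o(1)\|f\|_q .
$$
The sets $Z_r'$ are disjoint, so $\big(\sum_r\|(B^0_r)^*f\|_q^q\big)^{1/q}\leq(1+o(1))\|f\|_q$.
\end{proof}

\subsection*{Conclusion of the proof}
Fix a large $M$. Let $\Theta=\Z_M^d$ and $\Omega'=\Omega^d\times\{\pm1\}^\Theta$, and put $B_r^1=RB_r^0P$. This is a scalar convolution operator on $\Omega'$, because $B_r^0$ acts on each component by convolution and the $r_\theta$ are characters. Let $\eta'=R(\eta^{\otimes d})$. By \eqref{eq: PR} and \eqref{eq: common}, $\|\eta'\|_p\leq\sqrt p$ and $\|B_r^1\eta'\|_p\geq1$. Choose $\psi_r'$ on $\Z_M\times\Omega'$ with $\|\psi_r'\|_q\leq1$ and $\int(\xi\otimes B_r^1\eta')\,\psi_r'=1$.

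Consider the group $\Gamma=\Z_M\times\Omega'\times\Z_d^2$, with counting measure on the last factor. Writing $\tau$ for translation in that factor, set
\begin{align*}
C_s&=K_s\otimes I\otimes\tau_{(-s,0)},&\varphi_s&=\eta_s\otimes\eta'\otimes\delta_{(s,0)},\\
B_r&=I\otimes B_r^1\otimes\tau_{(0,r)},&\psi_r&=\psi_r'\otimes\delta_{(0,r)} .
\end{align*}
Properties (a) and (b) on $\Gamma$ follow from Lemmas~\ref{l: col} and~\ref{l: row}. Properties (c) and (d) hold by construction. After rescaling $\varphi_s$ and $\psi_r$, we may use counting measure on all of $\Gamma$.

It remains to pass to $\Z^n$. Write $\Gamma=\prod_{l=1}^n\Z_{M_l}$ and $Q=\prod_l\{0,\dots,M_l-1\}$. Each translate $z+Q\subset\Z^n$ is identified with $\Gamma$ by the quotient map. For a convolution operator $K$ on $\Gamma$, let $K^{(z)}f$ be $K(f|_{z+Q})$, extended by zero outside $z+Q$, and put
$$
\widetilde K=|Q|^{-1}\sum_{z\in\Z^n}K^{(z)} .
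$$
Then $\widetilde K$ is convolution with a finitely supported kernel, and it agrees with $K$ on periodic functions. Each point lies in exactly $|Q|$ translates of $Q$, so Jensen's inequality shows that $\widetilde C_s$ and $\widetilde B_r$ satisfy (a) and (b) with the same constants.

Extend $\varphi_s$ and $\psi_r$ periodically. Restrict the $\psi_r$ to a large box made of whole periods, and the $\varphi_s$ to the concentric box three times as large. For a large enough box, the truncation of $\varphi_{s'}$ does not affect $\widetilde B_r\widetilde C_s\varphi_{s'}$ on the smaller box. If that box contains $\nu$ periods, multiply the $\varphi_s$ by $\nu^{-1/p}$ and the $\psi_r$ by $\nu^{-1/q}$; then (d) holds. Only the values of $\varphi_s$ within a fixed distance of the smaller box enter (d), so we may discard the others. For large $\nu$, the norms in (c) then at most double.\qed

\subsection*{Proof of Corollary~\ref{c: SQ}}
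Sufficiency follows from Fubini's theorem. Conversely, by the closed graph theorem there is $C_X$ such that every multiplier has norm on $L^p(\R;X)$ at most $C_X$ times its norm on $L^p(\R)$. Let $k$ be finitely supported on $\Z^n$, and let $\pi:\Z^n\to\R$ be an injective homomorphism. Test $\pi_*k$ on sums of narrow bumps centred at points of $\pi(\Z^n)$. By (T2), convolution with $k$ has norm at most $C_X\cv k$ on $\ell^p(\Z^n;X)$.

Given a $d\times d$ matrix $a$ and vectors $x_s\in X$, apply this to $k=\sum a_{rs}B_r*C_s$ and to the function $\sum_s\varphi_sx_s$. Theorem~\ref{t: embed} gives
$$
\sum_r\Big\|\sum_sa_{rs}x_s\Big\|^p\lesssim C_X^p\|a\|_{\ell^p\to\ell^p}^p\sum_s\|x_s\|^p .
$$
By Kwapie\'n's theorem \cite{Kw}, the validity of this inequality for all matrices characterizes the spaces isomorphic to a subspace of a quotient of an $L^p$ space.\qed

\section{The Ornstein--Uhlenbeck operator}\label{s: OU}

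We prove Theorem~\ref{t: log}\,(iii). The main step concerns the operators $\cG_a$ of \eqref{eq: gauge}, for $a$ in the half-disc $\mathbb D_+=\{|a|<3,\ \Re a>0\}$.

\begin{lemma}\label{l: family}
There are operators $U_t^a$ on $L^p(\R^n)$, for $0\leq t\leq1/4$ and $a\in\mathbb D_+$, holomorphic in $a$ and strongly continuous in $t$, such that:
\begin{itemize}
\item[(i)] $U^a_{t+t'}=U_t^aU_{t'}^a$ for $t+t'\leq1/4$, and $\|U_t^a\|_p\lesssim_n(\cos\arg a)^{-n/2}$;
\item[(ii)] if $a$ is real and $\mu$ is supported in $[0,1/4]$, then $\|\int U_t^a\wrt\mu(t)\|_p\leq\cv\mu$;
\item[(iii)] for $a=e^{i\phi}$, we have $U_t^a=e^{-\alpha|x|^2/2}\exp(-te^{i\phi}\cL_n)\,e^{\alpha|x|^2/2}$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $Z$ be the Ornstein--Uhlenbeck process in $\R^n$ started at $0$, so that $Z_t$ has covariance $(1-e^{-2t})I$. For $a>0$ put
$$
X_t=e^{-t}x+\sqrt a\,Z_t,\qquad\Phi_t=\kappa\int_0^t(|X_s|^2-n)\wrt s,\qquad U_t^af(x)=e^{-nt/p}\,\E\big[f(X_t)e^{-i\Phi_t}\big].
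$$
The operators $F\mapsto e^{-nt/p}\,\E F(X_t,\vartheta-\Phi_t)$ form a $C_0$-semigroup of positive contractions on $L^p(\R^n\times\R/2\pi\Z)$, by Jensen's inequality. On functions $f(x)e^{i\vartheta}$ they act as $U_t^a$. So (T3) gives (ii). For Schwartz functions $f$, It\^o's formula gives
\begin{equation}\label{eq: ito}
U_t^af=f-\int_0^tU_s^a\,\cG_af\wrt s .
\end{equation}

Fix $0<t\leq1/4$. For $0\leq s\leq t$ write $Z_s=k_sZ_t+Z_s^0$, where $k_s$ is a real number and $Z^0$ is independent of $Z_t$. Given $X_t=y$, the path of $X$ is $\ell+\sqrt a\,Z^0$, where $\ell(s)=e^{-s}x+k_s(y-e^{-t}x)$ does not depend on $a$. Diagonalize the covariance of $Z^0$ in $L^2((0,t);\R^n)$. Its eigenvalues satisfy $0\leq\lambda_j\leq t$ and $\sum\lambda_j\leq nt$. Let $\ell_j\in\R$ be the corresponding coordinates of $\ell$. Gaussian integration shows that $U_t^a$ has the kernel
$$
e^{-nt/p+i\kappa nt}\,h_{a(1-e^{-2t})}(y-e^{-t}x)\prod_j(1+2i\kappa a\lambda_j)^{-1/2}\exp\Big(-\frac{i\kappa\ell_j^2}{1+2i\kappa a\lambda_j}\Big),
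$$
where $h_z(y)=(2\pi z)^{-n/2}e^{-|y|^2/(2z)}$. We take this as the definition of $U_t^a$ for $a\in\mathbb D_+$. There $|2\kappa a\lambda_j|\leq3/4$, and
$$
\Re\frac{i}{1+2i\kappa a\lambda_j}=\frac{2\kappa\lambda_j\Re a}{|1+2i\kappa a\lambda_j|^2}\geq0 .
$$
So the product is holomorphic in $a$ and bounded by $C(n)$. Since $\|h_z\|_1=(\cos\arg z)^{-n/2}$, the bound in (i) follows. By Vitali's theorem and the identity theorem, strong continuity, the semigroup law and \eqref{eq: ito} extend from real $a$ to $\mathbb D_+$.

Finally, let $a=e^{i\phi}$ and let $f$ be $e^{-\alpha|x|^2/2}$ times a Hermite polynomial of degree $k$. By \eqref{eq: gauge}, $\cG_af=ke^{i\phi}f$. Then \eqref{eq: ito} yields $U_t^af=\exp(-tke^{i\phi})f$. These functions span a dense subspace, which proves (iii).
\end{proof}

\subsection*{Proof of Theorem~\ref{t: log}\,(iii)}
Let $\mu$ be supported in $[s,Ns]$, with $\cv\mu=1$. Put $t_1=\frac12\log(p-1)$ and $t_2=1+t_1/\cos\phi$. Using smooth cutoffs and (T1), write $\mu=\mu_1+\mu_2+\mu_3$ with $\cv{\mu_j}\lesssim1$. Here $\mu_1$ is supported in $[s,Ns]\cap(0,1/4]$, $\mu_2$ in $[1/8,2t_2]$, and $\mu_3$ in $[t_2,\infty)$.

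By Lemma~\ref{l: haase}, $\|m_{\mu_2}(\cL_n)\|_p\lesssim1$. By (T1) and the maximum principle, $|\int e^{-(t-t_2)w}\wrt\mu_3(t)|\lesssim1$ for $\Re w\geq0$. Hence $|m_{\mu_3}(k)|\lesssim e^{-t_1k}$ for $k\geq0$. By Nelson's theorem \cite{Ne}, $\exp(-t_1\cL_n)$ is a contraction from $L^2(\gamma_n)$ to $L^p(\gamma_n)$, so $\|m_{\mu_3}(\cL_n)\|_p\lesssim1$.

For $\mu_1$, consider $\Psi(a)=\int U_t^a\wrt\mu_1(t)$ on the closure of the domain
$$
\mathcal D=\{a:\ 1/2<|a|<2,\ 0<\arg a<\phi/2+\pi/4\},
$$
which contains $e^{i\phi}$. By Lemmas~\ref{l: haase} and~\ref{l: family}, $\|\Psi(a)\|_p\lesssim_n\log N$ on $\overline{\mathcal D}$, and $\|\Psi(a)\|_p\lesssim1$ on the side $[1/2,2]$. Let $1-\beta\in(0,1)$ be the harmonic measure of that side at $e^{i\phi}$; it depends only on $p$. The two-constants theorem and Lemma~\ref{l: family}\,(iii) give
$$
\|m_{\mu_1}(\cL_n)\|_p=\|\Psi(e^{i\phi})\|_p\lesssim_n(\log N)^\beta .
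$$
This completes the proof of Theorem~\ref{t: log}, and with it that of Theorem~\ref{t: main}.\qed

\begin{thebibliography}{99}

\bibitem{Ar} C. Arhancet, \emph{Unconditionality, Fourier multipliers and Schur multipliers}, Colloq. Math. 127 (2012); arXiv:1111.1664.

\bibitem{Be} W. Beckner, \emph{Inequalities in Fourier analysis}, Ann. of Math. 102 (1975).

\bibitem{CD} A. Carbonaro, O. Dragi\v cevi\'c, \emph{Functional calculus for generators of symmetric contraction semigroups}, Duke Math. J. 166 (2017).

\bibitem{CMW} D. Celotto, S. Meda, B. Wr\'obel, \emph{$L^p$ spherical multipliers on homogeneous trees}, Studia Math. 247 (2019); arXiv:1607.05502.

\bibitem{CW} R. R. Coifman, G. Weiss, \emph{Transference methods in analysis}, CBMS Regional Conf. Ser. in Math. 31, Amer. Math. Soc., 1977.

\bibitem{Co} M. Cowling, \emph{Harmonic analysis on semigroups}, Ann. of Math. 117 (1983).

\bibitem{Dr} S. W. Drury, \emph{A counterexample to a conjecture of Matsaev}, Linear Algebra Appl. 435 (2011).

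\bibitem{Fe} C. Fefferman, \emph{The multiplier problem for the ball}, Ann. of Math. 94 (1971).

\bibitem{Fen} G. Fendler, \emph{Dilations of one parameter semigroups of positive contractions on $L^p$ spaces}, Canad. J. Math. 49 (1997).

\bibitem{GMMST} J. Garc\'ia-Cuerva, G. Mauceri, S. Meda, P. Sj\"ogren, J. L. Torrea, \emph{Functional calculus for the Ornstein--Uhlenbeck operator}, J. Funct. Anal. 183 (2001).

\bibitem{Ha} M. Haase, \emph{Transference principles for semigroups and a theorem of Peller}, J. Funct. Anal. 261 (2011).

\bibitem{HP} M. Haase, F. Pannasch, \emph{Holomorphic H\"ormander-type functional calculus on sectors and strips}, Trans. Amer. Math. Soc. 376 (2023).

\bibitem{He} D. He, \emph{Holomorphic calculus on $L^p(\ell^q)$ with optimal angle}, arXiv:2611.07430.

\bibitem{HMM} W. Hebisch, G. Mauceri, S. Meda, \emph{Holomorphy of spectral multipliers of the Ornstein--Uhlenbeck operator}, J. Funct. Anal. 210 (2004).

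\bibitem{Ja} S. Janson, \emph{On complex hypercontractivity}, J. Funct. Anal. 151 (1997).

\bibitem{Kr} C. Kriegler, \emph{Analyticity angle for non-commutative diffusion semigroups}, J. London Math. Soc. 83 (2011).

\bibitem{Kw} S. Kwapie\'n, \emph{On operators factorizable through $L_p$ space}, M\'em. Soc. Math. France 31--32 (1972).

\bibitem{LP} V. A. Liskevich, M. A. Perelmuter, \emph{Analyticity of submarkovian semigroups}, Proc. Amer. Math. Soc. 123 (1995).

\bibitem{Ne} E. Nelson, \emph{The free Markoff field}, J. Funct. Anal. 12 (1973).

\bibitem{Pi} G. Pisier, \emph{Non-commutative vector valued $L_p$-spaces and completely $p$-summing maps}, Ast\'erisque 247 (1998).

\bibitem{St} E. M. Stein, \emph{Topics in harmonic analysis related to the Littlewood--Paley theory}, Ann. of Math. Studies 63, Princeton Univ. Press, 1970.

\bibitem{Wr} B. Wr\'obel, \emph{Improved multiplier theorems on rank one noncompact symmetric spaces}, arXiv:2305.06039.

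\end{thebibliography}

\end{document}
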